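# Weak uniqueness fails for planar diffusions with time-dependent measurable coefficients, and the Cordes threshold is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a uniformly elliptic, driftless Itô equation in the plane whose solution is not unique in law from any starting point. Its diffusion matrix is a measurable function of $(t,x)$ with only three values, all diagonal. We also show that the constant in the Cordes condition is the exact threshold for weak uniqueness, and that the critical ellipticity ratio in dimension $d$ is $1+\Theta(d^{-1/2})$.

## 1. Introduction

A *coefficient* is a Borel map $A$ from $\mathbb R\times\mathbb R^d$ to the symmetric $d\times d$ matrices with $\lambda I\le A\le\Lambda I$ for some $0<\lambda\le\Lambda$. We study uniqueness in law (weak uniqueness) for
$$dX_t=\sqrt{2A(t,X_t)}\,dB_t,\qquad X_s=x. \tag{1}$$
Throughout, $|M|$ is the Frobenius norm, and *periodic* means $\mathbb Z^{1+d}$-periodic.

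### Previous results

Weak solutions always exist [K1]. They are unique in law if $d=1$, or if $d=2$ and $A$ does not depend on $t$ (Krylov and Stroock–Varadhan; see [SV, §7.3]). In every dimension, uniqueness holds for continuous coefficients [SV], for time-independent coefficients that are constant on each of finitely many polyhedra [BP], and under other restrictions on the discontinuities [CEF, K2, Ki].

Nadirashvili [N] proved that weak uniqueness can fail when $d\ge3$; see also Safonov [S]. To my knowledge, two basic questions have remained open.

**The plane with time-dependent coefficients.** This is the only case missing from the classification by dimension. The available Sobolev theory imposes conditions on the trace of the planar coefficient [DK, K3] or conditions of Cordes type [Do].

**Sharpness of the Cordes condition.** For a positive definite $N\times N$ matrix $M$, put $\mathsf c(M)=(\operatorname{tr}M)^2/|M|^2$. Then
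$$\min_{\gamma>0}|\gamma M-I|^2=N-\mathsf c(M),\qquad\text{attained at }\gamma=\operatorname{tr}M/|M|^2. \tag{2}$$
The elliptic Cordes condition [C] and its parabolic version are:

- **(E)** $A$ is independent of $t$ and $\inf\mathsf c(A)>d-1$.
- **(P)** $\inf\mathsf c(\operatorname{diag}(1,A))>d$.

Under (E), Sprekeler, Süli and Zhang [SSZ] proved that a periodic coefficient has a unique invariant density in $L^2$. Condition (E) is known to be sharp for the $W^{2,2}$ theory [T]. However, the classical examples are discontinuous at only one point, so weak uniqueness holds for them [CEF].

The recent counterexamples of Le–Sun–Tran [LST] and Dong–Li [DL] concern Sobolev and Alexandrov estimates, and do not decide either question.

### New results

Call $A$ *everywhere ill-posed* if, for every $(s,x)$, equation (1) has two weak solutions for which $X_{s+1}$ has different laws. In that case the Fokker–Planck–Kolmogorov (FPK) problem $\partial_t\mu=D^2:(A\mu)$, $\mu_s=\delta_x$, has infinitely many probability solutions, obtained by mixing the marginals.

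**Theorem 1.** In dimension $d=2$ there is an everywhere ill-posed periodic coefficient $A(t,x)$ that takes only the values
$$\operatorname{diag}(1,1),\qquad \operatorname{diag}(3,1),\qquad \operatorname{diag}(2,3160).$$
For every $\varepsilon>0$ there is also a three-valued diagonal example with $|A_{22}/A_{11}-1|\le\varepsilon$, and one with $|\operatorname{tr}A-1|\le\varepsilon$.

Two values never suffice in the plane, and neither of the last two statements holds with $\varepsilon=0$ (Section 5).

**Theorem 2.**

(a) Weak uniqueness holds from every starting point under (P) or (E). In particular it holds if $\sup|A-I|<1$.

(b) For every $d\ge2$ and $\varepsilon>0$ there is an everywhere ill-posed, periodic, diagonal, three-valued coefficient with
$$|A-I|^2\le1+\varepsilon .$$
It is independent of $t$ if $d\ge3$. By (2), it satisfies $\mathsf c(A)\ge d-1-\varepsilon$ and $\mathsf c(\operatorname{diag}(1,A))\ge d-\varepsilon$.

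Thus the constant in (P) is optimal for all $d\ge2$, and the constant in (E) for all $d\ge3$. Part (a) follows from classical ideas and I claim no novelty for it. I do not decide the case of equality in (P) or (E).

**Theorem 3.** For $d>144$ there is an everywhere ill-posed, periodic, diagonal, time-independent coefficient with all eigenvalues in $[1-12/\sqrt d,\,1+12/\sqrt d]$.

Let $R_d$ be the supremum of the ratios $\Lambda/\lambda$ that guarantee weak uniqueness in dimension $d$. Theorems 2(a) and 3 give
$$\frac{\sqrt d+1}{\sqrt d-1}\le R_d\le\frac{\sqrt d+12}{\sqrt d-12}\qquad(d>144).$$

**Theorem 4.** Each example $A$ above can be chosen as the $L^1_{\rm loc}$ limit of two sequences $A_n^0,A_n^1$ of smooth periodic coefficients, with common ellipticity constants, such that the following holds.

(i) For some $j$, the bounded solutions $u_n^\tau$ of $\partial_tu+A_n^\tau:D^2u=0$ for $t<1$, with $u(1,x)=\cos2\pi x_j$, satisfy $\inf_n|u_n^0(0,0)-u_n^1(0,0)|>0$.

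For $d\ge3$ the approximations are time-independent, and in addition:

(ii) For some quadratic form $g$, the solutions $u_n^\tau$ of $A_n^\tau:D^2u=0$ in the unit ball with boundary values $g$ satisfy $\inf_n|u_n^0(0)-u_n^1(0)|>0$.

(iii) The equation $D^2:(Ar)=0$ on $\mathbb T^d$ has two probability densities $r^0,r^1$ as solutions, and the effective matrices $\int Ar^0$ and $\int Ar^1$ are not proportional.

### Method

The starting point is the approach of [SSZ]. One works with the FPK equation, moves scalar factors between $A$ and the density $r$, and reads off the effective matrix from $r$. The basic object is then the flux $(r,rA)$, which determines $A$ projectively.

We apply this to two fluxes at once. Their averages are not proportional. We split them repeatedly into fine layers, each time with the same geometry for both, until they are proportional almost everywhere. They then define the same coefficient but different effective diffusions. The splitting rule is linear, so the problem reduces to a finite computation.

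Multiscale constructions for this problem go back to [N, S]. Our splitting trees are analogues of the laminates of convex integration [MS, AFS], which also underlie [LST, DL]. Lemma 6 uses perturbed test functions, as in [E].

## 2. Martingale problems and layering

Let $\Omega=\{\omega\in C([0,\infty);\mathbb R^d):\omega_0=0\}$, with its canonical filtration $(\mathcal F_t)$. Probability measures on $\Omega$ carry the weak topology. For $y=(y_0,\dots,y_d)=(s,x)$, put $Y^y_t=(s+t,x+\omega_t)$. Let $L_A=\partial_t+A:D^2$.

Let $\mathcal M(A,y)$ be the set of laws $P$ on $\Omega$ under which
$$\phi(Y_t^y)-\int_0^tL_A\phi(Y_r^y)\,dr$$
is a martingale for every $\phi\in C_c^\infty(\mathbb R^{1+d})$. These are exactly the laws of $X_{s+\cdot}-x$ for weak solutions of (1). Put $\mathcal M(A)=\bigcup_y\mathcal M(A,y)$.

We use the following standard facts from [SV] and [K1, Ch. 2]. The set $\mathcal M(A,y)$ is nonempty. Every $P\in\mathcal M(A,y)$ satisfies
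$$E|\omega_t-\omega_r|^4\le C|t-r|^2,\qquad P\Big(\sup_{t\le1}|\omega_t|\ge R\Big)\le Ce^{-cR^2}, \tag{3}$$
and Krylov's estimate
$$E\int_0^\infty e^{-t}|f(Y_t^y)|\,dt\le C\|f\|_{L^{d+1}(\mathbb R^{1+d})}. \tag{4}$$
The constants depend only on $d,\lambda,\Lambda$. By (3), all these laws form a tight family.

In this section all coefficients share the constants $\lambda,\Lambda$. Write $A_k\Rightarrow A$ if, along any subsequence, the conditions $y_k\to y$, $P_k\in\mathcal M(A_k,y_k)$ and $P_k\to P$ imply $P\in\mathcal M(A,y)$.

**Lemma 5.** Suppose that for all $\phi\in C_c^\infty$ and $\delta>0$ there are $\phi_k\in C_c^\infty$ with
$$\|\phi_k-\phi\|_\infty\to0,\qquad\limsup_k\|L_{A_k}\phi_k-L_A\phi\|_{L^{d+1}}\le\delta .$$
Then $A_k\Rightarrow A$. In particular this holds if $A_k\to A$ in $L^1_{\rm loc}$.

*Proof.* Let $y_k\to y$ and $P_k\to P$ be as in the definition. Estimate (4) passes to $P$ for $f\in C_c$. Hence the discounted occupation measure of $Y^y$ under $P$ has a density in $L^{(d+1)/d}$, and (4) holds under $P$ for all Borel $f$.

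Fix $\phi$, $\delta$, times $t_1<t_2$, and a continuous $\mathcal F_{t_1}$-measurable $\Psi$ with $|\Psi|\le1$. Choose $g\in C_c$ with $\|g-L_A\phi\|_{L^{d+1}}\le\delta$. The function
$$G(y,\omega)=\Psi(\omega)\Big[\phi(Y^y_{t_2})-\phi(Y^y_{t_1})-\int_{t_1}^{t_2}g(Y^y_t)\,dt\Big]$$
is bounded and jointly continuous. The martingale identity for $\phi_k$ and (4) give
$$|E^PG(y,\cdot)|=\lim_k|E^{P_k}G(y_k,\cdot)|\le2Ce^{t_2}\delta .$$
Replacing $g$ by $L_A\phi$ changes the left side by at most $Ce^{t_2}\delta$. Letting $\delta\to0$ proves the martingale identity under $P$. For the last assertion, take $\phi_k=\phi$. ∎

For $S=(S_0,\dots,S_d)\in(0,\infty)^{d+1}$, write
$$[S]=S_0^{-1}\operatorname{diag}(S_1,\dots,S_d).$$
The vector $S$ plays the role of the flux $(r,rA)$.

**Lemma 6 (layering).** Let $S',S''\in(0,\infty)^{d+1}$ satisfy $S'_j=S''_j$ for some $j\in\{0,\dots,d\}$. Let $\theta\in(0,1)$ and $\bar S=\theta S'+(1-\theta)S''$. Let $S(\cdot)$ be the 1-periodic function equal to $S'$ on $[0,\theta)$ and to $S''$ on $[\theta,1)$. Suppose $A=[\bar S]$ on a Borel set $U$, and define
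$$A_k(y)=[S(ky_j)]\ \text{ on }U,\qquad A_k=A\ \text{ off }U.$$
Then $A_k\Rightarrow A$.

*Proof.* Put $\mathcal D_0=\partial_t$ and $\mathcal D_l=\partial_{x_l}^2$ for $l\ge1$. Fix $\phi\in C_c^\infty$ and let $g=L_A\phi$. On $U$ we have $\sum_l\bar S_l\mathcal D_l\phi=\bar S_0g$. Also $S(\cdot)-\bar S=\chi(\cdot)(S'-S'')$, where $\chi$ is the periodic extension of $1_{[0,\theta)}-\theta$. Therefore, on $U$,
$$S_0(ky_j)\,(L_{A_k}\phi-g)=\sum_lS_l(ky_j)\mathcal D_l\phi-S_0(ky_j)g=\bar S_j\,\chi(ky_j)F,$$
where
$$F=\frac{1_U}{\bar S_j}\Big[\sum_l(S'_l-S''_l)\mathcal D_l\phi-(S'_0-S''_0)g\Big].$$
The function $F$ is bounded, compactly supported and independent of $k$.

Let $b_k$ be the coefficient of $\mathcal D_j$ in $L_{A_k}$. Since $S_j(\cdot)\equiv\bar S_j$, we have $b_k=\bar S_j/S_0(ky_j)$ on $U$. So on all of $\mathbb R^{1+d}$,
$$L_{A_k}\phi-g=b_k\,\chi(ky_j)F .$$

Take $\tilde F\in C_c^\infty$ and a smooth 1-periodic $\tilde\chi$ of mean zero. Let $\ell\in\{1,2\}$ be the order of $\mathcal D_j$, and let $\psi$ be smooth and 1-periodic with $\psi^{(\ell)}=\tilde\chi$. Put
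$$\phi_k=\phi-k^{-\ell}\psi(ky_j)\tilde F.$$
Then $\phi_k\to\phi$ uniformly, and
$$L_{A_k}\phi_k-g=b_k\big[\chi(ky_j)F-\tilde\chi(ky_j)\tilde F\big]+O(1/k),$$
with the remainder supported in $\operatorname{supp}\tilde F$. Hence
$$\limsup_k\|L_{A_k}\phi_k-g\|_{L^{d+1}}\le\max(1,\Lambda)\Big(\|F-\tilde F\|_{L^{d+1}}+\|\chi-\tilde\chi\|_{L^{d+1}(0,1)}\|\tilde F\|_{L^{d+1}}\Big).$$
Choosing first $\tilde F$ and then $\tilde\chi$ makes this arbitrarily small, so Lemma 5 applies. ∎

**Lemma 7.** Let $A_k$ and $A$ be periodic with $A_k\Rightarrow A$. If $\mathcal O$ is open and $\mathcal M(A)\subset\mathcal O$, then $\mathcal M(A_k)\subset\mathcal O$ for all large $k$.

*Proof.* Otherwise there are $P_k\in\mathcal M(A_k,y_k)\setminus\mathcal O$ along a subsequence. By periodicity we may take $y_k\in[0,1]^{1+d}$. By tightness, a further subsequence has $y_k\to y$ and $P_k\to P$. Then $P\in\mathcal M(A,y)\setminus\mathcal O$, a contradiction. ∎

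## 3. A finite criterion for nonuniqueness

Products of vectors in $\mathbb R^m$ are taken componentwise, and $\mathbf 1=(1,\dots,1)$. A *state* is a pair $(p,z)\in(0,\infty)^m\times\mathbb R^m$. It *splits in direction $i$ with weight $\theta\in(0,1)$* into the states $(p',z')$ and $(p'',z'')$ if
$$p=\theta p'+(1-\theta)p'',\qquad pz=\theta p'z'+(1-\theta)p''z'',\qquad p'_i=p''_i,\quad z'_i=z''_i. \tag{5}$$
These relations are preserved when all three states are transformed by
$$(p,z)\mapsto(cp,\ b\mathbf 1+\alpha z),\qquad c>0,\quad b,\alpha\in\mathbb R. \tag{6}$$

**Definition.** A *contracting scheme* consists of a finite nonempty set $Z\subset\mathbb R^m\setminus\mathbb R\mathbf 1$ and, for each $\zeta\in Z$, a finite binary tree $T_\zeta$ of splittings with root $(\mathbf 1,\zeta)$. Each leaf is marked as one of two types:

- a *final* leaf has $z\in\mathbb R\mathbf 1$;
- an *active* leaf has the form $(c\mathbf 1,\ b\mathbf 1+\alpha\zeta')$ with $\zeta'\in Z$ and $|\alpha|<1$.

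Each tree must have at least one final leaf.

Fix a surjection $\pi:\{0,\dots,d\}\to\{1,\dots,m\}$ and constants $c_0=1$, $c_1,\dots,c_d>0$. Define
$$\mathsf A(p)=\big[(c_jp_{\pi(j)})_{j=0}^d\big].$$
This matrix is unchanged when $p$ is multiplied by a positive scalar. We speak of the *autonomous case* if $\pi$ is already surjective on $\{1,\dots,d\}$.

**Proposition 8.** Given a contracting scheme, there are constants $\lambda,\Lambda$ and positive diagonal matrices $\bar A^0\ne\bar A^1$ with the following property.

For $\tau=0,1$, let $\mathcal O^\tau$ be any open neighbourhood of the law $P_*^\tau$ of $\sqrt{2\bar A^\tau}\,B$. Then there are a periodic coefficient $A$ and smooth periodic coefficients $A_n^\tau$, all with constants $\lambda,\Lambda$, such that:

1. every value of $A$ is $\mathsf A(p)$ for a final leaf $(p,z)$ of the scheme;
2. $A_n^\tau\to A$ in $L^1_{\rm loc}$ for both values of $\tau$;
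3. $\mathcal M(A_n^\tau)\subset\mathcal O^\tau$ for all $n$ and $\tau$.

In the autonomous case all these coefficients are independent of $t$, and $\bar A^0,\bar A^1$ are not proportional.

*Proof.* **Step 1: an infinite tree.** Start with one tree $T_{\zeta_0}$, called generation 1. At every active leaf $(c\mathbf 1,b\mathbf 1+\alpha\zeta')$, attach the image of $T_{\zeta'}$ under (6). Its final leaves still have $z\in\mathbb R\mathbf 1$. Its active leaves have the form
$$\big(cc'\mathbf 1,\ (b+\alpha b')\mathbf 1+\alpha\alpha'\zeta''\big),$$
so we can repeat indefinitely.

Let $\rho<1$ bound all $|\alpha|$ in the scheme, and let $K$ bound all $|b|$ and all $\|z\|_\infty$ in it. An active leaf of generation $n$ has $|\alpha|\le\rho^n$ and $|b|\le K(1+\dots+\rho^{n-1})$. Hence every node $v=(p_v,z_v)$ of the infinite tree satisfies
$$\|z_v\|_\infty\le M:=K/(1-\rho).$$

Let $w(v)$ be the product of the weights ($\theta$ or $1-\theta$) on the path from the root to $v$. Each $T_\zeta$ has a final leaf. So there is $\vartheta<1$ such that the active leaves of generation $n$ have total weight at most $\vartheta^n$.

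**Step 2: two families of fluxes.** Put
$$p_v^0=p_v,\qquad p_v^1=p_v\Big(\mathbf 1+\frac{z_v}{2M}\Big).$$
Then $\frac12p_v\le p_v^1\le\frac32p_v$. Up to scalar factors, $p_v$ takes finitely many values. So all the matrices $\mathsf A(p_v^\tau)$ have common ellipticity constants $\lambda,\Lambda$.

If $v$ splits into $v',v''$ in direction $i$, then (5) gives
$$p_v^\tau=\theta p_{v'}^\tau+(1-\theta)p_{v''}^\tau,\qquad(p_{v'}^\tau)_i=(p_{v''}^\tau)_i\qquad(\tau=0,1). \tag{7}$$
At a final leaf, $p_v^1$ is a scalar multiple of $p_v^0$, so
$$\mathsf A(p_v^0)=\mathsf A(p_v^1). \tag{8}$$
Let $\bar A^\tau=\mathsf A(p_{\rm root}^\tau)$. Since $\zeta_0\notin\mathbb R\mathbf 1$ and $\pi$ is surjective, these two matrices differ. In the autonomous case they are not proportional.

**Step 3: a common geometry.** Consider a finite subtree that contains the root and in which every node has zero or two children. We assign to its leaves periodic Borel sets $U_v$ that partition $\mathbb R^{1+d}$, and we define $\hat A^\tau=\mathsf A(p_v^\tau)$ on $U_v$. We maintain
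$$\mathcal M(\hat A^\tau)\subset\mathcal O^\tau\quad(\tau=0,1),\qquad\operatorname{vol}(U_v)<2w(v), \tag{9}$$
where vol is the measure within one period cell. For the root alone, take $U=\mathbb R^{1+d}$. Then (9) holds because $\mathcal M(\bar A^\tau)=\{P_*^\tau\}$.

Suppose a current leaf $v$ splits in direction $i$ with weight $\theta$. Choose $j\in\pi^{-1}(i)$, with $j\ne0$ in the autonomous case. For a positive integer $k$, put
$$U_{v'}=\{y\in U_v:ky_j\bmod1\in[0,\theta)\},\qquad U_{v''}=U_v\setminus U_{v'} .$$
By (7), Lemma 6 applies for each $\tau$. By Lemma 7, both inclusions in (9) persist for all large $k$. The volume bounds also persist for large $k$, since $\operatorname{vol}(U_{v'})\to\theta\operatorname{vol}(U_v)$. Fix one such $k$.

**Step 4: the limit.** Split the nodes one at a time, generation by generation. Let $\hat A_n^\tau$ be the coefficients obtained after completing generation $n$, which takes finitely many splittings.

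Set $A=\mathsf A(p_v)$ on $U_v$ for every final leaf $v$ of the infinite tree. The sets belonging to active leaves of generation $n$ have total volume at most $2\vartheta^n$. So $A$ is defined almost everywhere, and on the remaining null set we give it any one of the permitted values. By (8), both $\hat A_n^0$ and $\hat A_n^1$ equal $A$ off a set of volume at most $2\vartheta^n$.

Finally, let $A_n^\tau$ be a mollification of $\hat A_n^\tau$ within distance $1/n$ of it in $L^1([0,1]^{1+d})$. By Lemmas 5 and 7, a sufficiently fine mollification also satisfies $\mathcal M(A_n^\tau)\subset\mathcal O^\tau$. ∎

**Corollary 9.** If the neighbourhoods $\mathcal O^\tau$ are small enough, then $A$ is everywhere ill-posed and Theorem 4(i) holds. In the autonomous case, Theorem 4(ii) and (iii) hold as well.

*Proof.* We impose finitely many smallness conditions on $\mathcal O^\tau$.

*Ill-posedness and (i).* Choose $j$ with $\bar A^0_{jj}\ne\bar A^1_{jj}$. The functional $J(P)=E^P\cos(2\pi\omega_1^j)$ is continuous, and $J(P_*^\tau)=\exp(-4\pi^2\bar A^\tau_{jj})$. Take the neighbourhoods so that $J(\mathcal O^0)$ and $J(\mathcal O^1)$ are a positive distance apart.

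Fix any $y$ and let $P_n^\tau\in\mathcal M(A_n^\tau,y)$. By tightness and Lemma 5, subsequences converge to laws $P^\tau\in\mathcal M(A,y)$. They satisfy $J(P^0)\ne J(P^1)$, so $A$ is everywhere ill-posed. For $y=0$ we have $u_n^\tau(0,0)=J(P_n^\tau)$, which gives (i).

*(ii).* Since $\bar A^0,\bar A^1$ are not proportional, there is a quadratic form $g$ with $\bar A^0:D^2g=0$ and $\bar A^1:D^2g=1$. Let $T$ be the exit time of $\omega$ from the unit ball, and put $\Phi=g(\omega_T)1_{T<\infty}$.

The function $\Phi$ is bounded and $P_*^\tau$-almost surely continuous. So $P\mapsto E^P\Phi$ is continuous at $P_*^0$ and $P_*^1$. By Itô's formula, its values there are $0$ and $E^{P_*^1}T>0$. For $y=0$ we have $u_n^\tau(0)=E^{P_n^\tau}\Phi$, so small neighbourhoods give (ii).

*(iii).* Let $V(P)=\frac12E^P[\omega_1\otimes\omega_1]$. This functional is continuous on the set of laws satisfying (3). Given $\delta>0$, we can therefore arrange that
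$$\Big|E^P\int_0^1A_n^\tau(Y_t^y)\,dt-\bar A^\tau\Big|=|V(P)-\bar A^\tau|\le\delta\qquad\text{for all }y\text{ and }P\in\mathcal M(A_n^\tau,y).$$
Let $r_n^\tau$ be the invariant probability density of the smooth diffusion on $\mathbb T^d$. Averaging over the starting point gives $|\int A_n^\tau r_n^\tau-\bar A^\tau|\le\delta$.

Let $f\ge0$ be $\mathbb Z^d$-periodic, and put $Q_l=x+l+[0,1)^d$ for $l\in\mathbb Z^d$. By Cauchy–Schwarz, (3) and (4), the diffusion started at $x$ satisfies
$$E\int_0^1f(X_t)\,dt\le\sum_l\Big(E\int_0^1(f^21_{Q_l})(X_t)\,dt\Big)^{1/2}P\big(X_{[0,1]}\cap Q_l\ne\emptyset\big)^{1/2}\le C\|f\|_{L^{2d+2}(\mathbb T^d)} .$$
Averaging over $x$ shows that $r_n^\tau$ is bounded in $L^{(2d+2)/(2d+1)}$. Let $r^\tau$ be a weak limit point; it is a probability density.

Since $A_n^\tau\to A$ in $L^{2d+2}(\mathbb T^d)$, we get $D^2:(Ar^\tau)=0$ and $|\int Ar^\tau-\bar A^\tau|\le\delta$. A small $\delta$ gives (iii). ∎

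## 4. Two contracting schemes

### 4.1. Three coordinates

**Lemma 10.** For $0<\beta\le1/40$ there is a contracting scheme with $m=3$ in which every final leaf has $p$ proportional to one of
$$(1,\,1+20\beta,\,\beta),\qquad(1,\,1-20\beta,\,\beta),\qquad(1,\,1,\,2/\beta-1).$$

*Proof.* Let $\zeta=(0,0,1)$ and $Z=\{\zeta\}$. Put
$$\eta=\frac{2\beta}{1+\beta}<\frac1{20},\qquad\nu=\frac4{4-3\eta},\qquad\alpha=\nu(\nu-2\eta).$$
We use the following states.

| State | $p$ | $z$ |
|---|---|---|
| $N_0$ (root) | $(1,1,1)$ | $(0,0,1)$ |
| $N_1$ | $(1,1,2-\eta)$ | $(2\eta,\,0,\,2/(2-\eta))$ |
| $N_2$ | $(1,1,4-3\eta)$ | $(2\eta,2\eta,\nu)$ |
| $D(u,v)$ | $(1,1,\eta)$ | $(u,v,0)$ |
| $E_\pm(b)$ | $(1,1\pm10\eta,\eta)$ | $(b,b,0)$ |
| $G$ (active) | $(4-3\eta)\mathbf 1$ | $(\nu-\alpha,\nu-\alpha,\nu)$ |
| $H(b)$ (active) | $\mathbf 1$ | $(b,b,-b)$ |
| $F_0$ (final) | $(\eta,\eta,4-3\eta)$ | $\nu\mathbf 1$ |
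| $F_\pm(b)$ (final) | $(1,1\pm20\beta,\beta)$ | $b\mathbf 1$ |

The tree is given by five rules. In each rule, the table shows that the two children agree in the coordinate of the splitting direction. We check the averaging identities in (5).

1. **$N_0\to N_1,\ D(-2\eta,0)$, in direction 2, with $\theta=\frac12$.** The average of $p$ is $\mathbf 1$. The average of $pz$ is
$$\tfrac12(2\eta,0,2)+\tfrac12(-2\eta,0,0)=(0,0,1).$$

2. **$N_1\to N_2,\ D(2\eta,-2\eta)$, in direction 1, with $\theta=\frac12$.** The average of $p$ is $(1,1,2-\eta)$. The average of $pz$ is
$$\tfrac12(2\eta,2\eta,4)+\tfrac12(2\eta,-2\eta,0)=(2\eta,0,2).$$

3. **$N_2\to G,\ F_0$, in direction 3, with $\theta=\frac14$.** The third coordinates are unchanged. In each of the first two coordinates, $p$ averages to $\frac14(4-3\eta)+\frac34\eta=1$, and $pz$ averages to $\nu-\alpha/\nu=2\eta$.

4. **$D(u,v)\to E_+(b_+),\ E_-(b_-)$, in direction 3, with $\theta=\frac12$,** where $b_\pm=u\pm\frac{v-u}{10\eta}$. The average of $p$ is $(1,1,\eta)$. The average of $pz$ is
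$$\big(u,\ u+5\eta(b_+-b_-),\ 0\big)=(u,v,0).$$

5. **$E_\pm(b)\to H(b),\ F_\pm(b)$, in direction 1, with $\theta=\eta/2$.** Since $(1-\theta)\beta=\eta/2$, the average of $p$ is $(1,1\pm10\eta,\eta)$. All three states have $z_1=z_2=b$. The third coordinate of $pz$ averages to $-b\eta/2+b\eta/2=0$.

It remains to check contraction at the active leaves.

At $G$ we have $z=(\nu-\alpha)\mathbf 1+\alpha\zeta$. Clearly $\alpha>0$, and $\alpha<1$ because
$$\nu-\frac1\nu=\frac{3\eta}{4-3\eta}+\frac{3\eta}4<2\eta .$$

At $H(b)$ we have $z=b\mathbf 1-2b\zeta$. The values of $b$ that occur are $-2\eta\pm\frac15$ and $2\eta\mp\frac25$. Hence $|2b|\le4\eta+\frac45<1$.

Finally, $(\eta,\eta,4-3\eta)=\eta\,(1,1,2/\beta-1)$. ∎

**Proof of Theorem 2(b).** Apply Corollary 9 to this scheme. Take $\pi(1)=2$, $\pi(2)=3$, and $\pi(j)=1$ for $j=0$ and $j\ge3$. Take $c_2=\beta^2$ and all other $c_j=1$. This is the autonomous case when $d\ge3$. The values of $A$ are
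$$\operatorname{diag}(1\pm20\beta,\ \beta^3,\ 1,\dots,1),\qquad\operatorname{diag}(1,\ 2\beta-\beta^2,\ 1,\dots,1).$$
So $|A-I|^2\le1+400\beta^2$, and we take $\beta$ small. ∎

**Proof of Theorem 1.** Let $d=2$.

- The preceding example has $|\operatorname{tr}A-1|\le21\beta$.
- The same $\pi$ with $\beta=1/40$ and $(c_1,c_2)=(2,40)$ gives the three matrices in the theorem.
- The choice $(\pi(0),\pi(1),\pi(2))=(3,1,2)$ with $c_1=c_2=1$ gives $A_{22}/A_{11}\in\{1,\,1\pm20\beta\}$. ∎

### 4.2. Many coordinates

**Lemma 11.** For $n>64$ there is a contracting scheme with $m=2n+1$ in which every final leaf has $p_m=1$ and $\|p-\mathbf 1\|_\infty\le8/\sqrt n$.

*Proof.* Divide $\{1,\dots,2n\}$ into two blocks of size $n$. Let $Z$ consist of the vectors that have entries $\pm1$ on one block and vanish elsewhere. Fix $\zeta\in Z$, and let $i_1,\dots,i_n$ list the block on which it vanishes.

Let $\xi$ be uniformly distributed on $\{\pm1\}^n$. Put $W=\sum_l\xi_l$ and $\sigma=\operatorname{sgn}W$, with $\operatorname{sgn}0=0$. Set
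$$\epsilon=\frac4{\sqrt n},\qquad a=\frac1{\epsilon\,E|W|},\qquad\zeta^\xi=-\sum_l\xi_le_{i_l}\in Z .$$
Hölder's inequality gives $E|W|\ge(EW^2)^{3/2}(EW^4)^{-1/2}\ge\sqrt{n/3}$. Hence $2a\le\sqrt3/2<1$. Also $2\epsilon<1$.

Define the states
$$p(\xi)=\mathbf 1+\epsilon\sigma\zeta,\qquad z(\xi)=aW\mathbf 1+a\zeta^\xi .$$
Since $\zeta$ and $\zeta^\xi$ have disjoint supports,
$$p(\xi)z(\xi)=aW\mathbf 1+a\epsilon|W|\zeta+a\zeta^\xi. \tag{10}$$
Thus $Ep=\mathbf 1$ and $E(pz)=\zeta$.

Form a binary tree by revealing $\xi_1,\dots,\xi_n$ in order. At depth $l$, the state is the one whose vectors $p$ and $pz$ are the conditional expectations of $p(\xi)$ and $p(\xi)z(\xi)$ given $\xi_1,\dots,\xi_l$. The root is $(\mathbf 1,\zeta)$.

Coordinate $i_l$ of $p(\xi)$ is $1$, and coordinate $i_l$ of (10) is $a(W-\xi_l)$. Neither depends on $\xi_l$. So the $l$-th step is a splitting in direction $i_l$ with weight $\frac12$.

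At depth $n$, split $(p(\xi),z(\xi))$ in direction $m$, with weight $\frac12$, into
$$(\mathbf 1,\ aW\mathbf 1+2a\zeta^\xi)\qquad\text{and}\qquad(\mathbf 1+2\epsilon\sigma\zeta,\ aW\mathbf 1).$$
Relation (5) follows from (10). The first leaf is active, with factor $2a<1$. The second is final and satisfies the stated bounds. ∎

**Proof of Theorem 3.** Let $n=\lfloor(d-1)/2\rfloor$. Then $n\ge4d/9>64$, so $8/\sqrt n\le12/\sqrt d$. Take $\pi(j)=j$ for $1\le j\le2n$, $\pi(j)=m$ otherwise, and all $c_j=1$. Since $d\ge2n+1$, this is the autonomous case. Apply Corollary 9. ∎

All the examples were obtained from Corollary 9, so **Theorem 4** is proved as well.

## 5. The matching uniqueness results

**Proof of Theorem 2(a).** We use the renormalization of the FPK equation from [SSZ], here in space-time and for measures. Assume (P). By (2), there are $\kappa<1$ and a Borel function $\gamma$ such that
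$$\Gamma=(\gamma-1,\ \gamma A-I)\quad\text{satisfies}\quad|\Gamma|\le\kappa .$$
In particular $\gamma\ge1-\kappa>0$.

*Step 1: square-integrable initial densities.* Let $X$ be a weak solution such that $X_s$ has a density $\varrho\in L^2$. Define finite positive measures by
$$\mu(f)=E\int_s^\infty e^{-(t-s)}f(t,X_t)\,dt,\qquad\tilde\mu=\mu/\gamma .$$
Itô's formula for $\phi=e^{i(\xi_0t+\xi\cdot x)}$ gives $\int(L_A\phi-\phi)\,d\mu=-e^{i\xi_0s}\hat\varrho(\xi)$. In terms of Fourier transforms,
$$\widehat{\tilde\mu}=h+\mathsf K\cdot\widehat{\Gamma\tilde\mu},\qquad h=\frac{e^{i\xi_0s}\hat\varrho(\xi)}{1+|\xi|^2-i\xi_0},\qquad\mathsf K=\frac{(i\xi_0-1,\ -\xi\otimes\xi)}{1+|\xi|^2-i\xi_0}. \tag{11}$$
Here $h\in L^2(\mathbb R^{1+d})$ and $|\mathsf K|\le1$.

Let a subscript $\epsilon$ denote convolution with a nonnegative mollifier. Positivity of $\tilde\mu$ gives $|(\Gamma\tilde\mu)_\epsilon|\le\kappa\tilde\mu_\epsilon$. By (11) and Plancherel's theorem,
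$$\|\tilde\mu_\epsilon\|_2\le C\|h\|_2+\kappa\|\tilde\mu_\epsilon\|_2 .$$
These norms are finite, so they are bounded uniformly in $\epsilon$, and $\tilde\mu\in L^2$. The difference $q$ of two $L^2$ solutions of (11) satisfies $\|q\|_2\le\kappa\|q\|_2$, so it vanishes. Thus $\mu$ is determined by $(s,\varrho)$.

*Step 2: all initial densities.* Fix $f\in C_c^\infty(\mathbb R^{1+d})$. Let $A_n$ be mollifications of $A$, and let $u_n$ be the bounded solution of $L_{A_n}u_n-u_n=-f$. Then $|u_n|\le\|f\|_\infty$. By the Krylov–Safonov theorem [KS], the $u_n$ are locally Hölder continuous uniformly in $n$. So a subsequence converges locally uniformly to a bounded continuous function $u$.

Start the $A_n$-diffusions from $(s,\varrho)$. Their laws are tight. Every limit point solves (1) with this initial law, since the proof of Lemma 5 applies unchanged to a random starting point. By Step 1, every solution with $\varrho\in L^2$ therefore satisfies
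$$\mu(f)=\int u(s,x)\varrho(x)\,dx. \tag{12}$$
Conditioning on $\{\varrho(X_s)\le N\}$ and letting $N\to\infty$ extends (12) to all initial densities.

*Step 3: deterministic starting points.* Let $P\in\mathcal M(A,y)$. By (4), $\omega_t$ has a density for almost every $t$. For such $t$, (12) gives
$$E\int_t^\infty e^{-r}f(Y_r^y)\,dr=e^{-t}Eu(Y_t^y).$$
Letting $t\downarrow0$ yields $E\int_0^\infty e^{-r}f(Y_r^y)\,dr=u(y)$, which does not depend on $P$. Since $f$ is arbitrary, the one-time marginals are unique for every starting point. This implies uniqueness in law [SV, Theorem 6.2.3].

If $\sup|A-I|<1$, then (P) holds by (2). Under (E), put $\gamma=\operatorname{tr}A/|A|^2$. Then $\sup|\gamma A-I|<1$, so uniqueness holds for $\gamma A$. A random time change gives a bijection between the solutions for $A$ and those for $\gamma A$ [SV, §6.5]. ∎

**Optimality of Theorem 1.** Let $d=2$.

*Constant trace.* If $\operatorname{tr}A\equiv1$, then $|A|^2=1-2\det A\le1-2\lambda^2$, so (P) holds.

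*Isotropy.* If $A=a(t,x)I$, dilate space so that $a\ge1$. Since $(1+2a)^2-2(1+2a^2)=4a-1$ and $a$ is bounded, (P) holds.

*Two values.* After a linear change of $x$, the two values are $I$ and $\operatorname{diag}(t_1^2,t_2^2)$ with $t_i>0$. Put $t_0=1$. By Heron's formula, positive numbers $\sigma_0,\sigma_1,\sigma_2$ satisfy $\mathsf c(\operatorname{diag}(\sigma_0^2,\sigma_1^2,\sigma_2^2))>2$ exactly when they are the sides of a nondegenerate triangle. It therefore suffices to find $\sigma$ such that both $(\sigma_i)$ and $(t_i\sigma_i)$ form such triangles, because the rescaling $x_i\mapsto\sigma_ix_i/\sigma_0$ then gives (P).

If two of the $t_i$ are equal, give those two sides length 1 and make the third side short. Otherwise, label the indices so that $t_a<t_b<t_c$. Choose $\sigma_a,\sigma_c>0$ with $t_a\sigma_a+t_c\sigma_c=t_b(\sigma_a+\sigma_c)$, and take $\sigma_b$ slightly smaller than $\sigma_a+\sigma_c$. In both cases weak uniqueness follows, so three is the least possible number of values in Theorem 1.
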